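\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\inte}{int}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}

\title{Open strings sew up to Liouville quantum gravity}
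\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two independent random ideal $n$-gons, drawn from the exponentially renormalised Weil--Petersson measure and sewn along their arches, uniformize as $n\to\infty$ to the $\sqrt2$-Liouville quantum gravity sphere decorated by $\mathrm{SLE}_8$. In particular, Polyakov's measure on $\cM_{0,k}$ at central charge $-2$ is a limit of weighted Weil--Petersson measures.
\end{abstract}
\maketitle

\section{Introduction}

Mirzakhani's work \cite{Mir} turned the Weil--Petersson measure into a solvable model of two-dimensional gravity. For \emph{open strings}, i.e.\ crowned hyperbolic surfaces, this measure usually has infinite mass. Two renormalisations are in use: Chekhov's action \cite{Che} and the potential of Goncharov and Sun \cite{GS1}. Huang and Telpukhovskiy \cite{HT1} compute Chekhov's volumes for every topological type. These volumes are now known to be Mellin transforms of the Goncharov--Sun volumes \cite{GS2}, and recursions for them are developed in \cite{GS2,HT2}.\medskip

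The renormalised measures are meant to be measures on string worldsheets. Since Polyakov \cite{Pol}, however, a random worldsheet has had a quite different description, as a random conformal metric governed by Liouville theory. One expects the two descriptions to agree: a random hyperbolic surface with very many cusps, once uniformized, should become a \emph{Liouville quantum gravity} (LQG) surface; see \cite{CDE}. Volume formulae do not decide this, because they do not say where uniformization puts the cusps. Nor do the known continuum theories. The Schwarzian measures of \cite{GS2} describe boundary reparametrisations, and the convergence of Weil--Petersson spheres to the Brownian sphere, due to Budd and Curien \cite{BC}, concerns distances. Conformal convergence to LQG is known for certain random graphs, notably by work of Gwynne--Miller--Sheffield \cite{GMS2} and Holden--Sun \cite{HS2}. We know of no such theorem for a measure of Weil--Petersson type.\medskip

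We prove one for the closed string obtained by sewing two open strings together (Theorem~\ref{thm:main}). We then recover Polyakov's measure on moduli space from hyperbolic geometry (Corollary~\ref{cor:polyakov}).

\subsection{Main results}

\begin{notation}
Fix a coupling constant $a>0$. We use the following throughout.
\begin{itemize}
\item A \emph{necklace} is an ideal $n$-gon with a horocycle at each of its tines $q_0,\ldots,q_{n-1}$, such that cyclically consecutive horocycles are tangent. We put $q_n=q_0$.
\item $\cN_n$ is the moduli space of necklaces and $\Omega_n$ is its Weil--Petersson volume form (Definition~\ref{defn:form}). For odd $n$ each ideal $n$-gon underlies exactly one necklace, so $\cN_n$ is the space $\cM_{\DD_n}$ of \cite{HT1}.
\item $W=\sum_jh_j$, where $h_j$ is the length of the horocyclic arc at $q_j$. A \emph{random necklace} has law proportional to the exponential volume form $e^{-aW}\Omega_n$ of \cite{GS1}.
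\item $X_n$ is the complete hyperbolic sphere with $n$ cusps obtained by sewing a random necklace to the mirror image of an independent one, arch to arch and horocycle to horocycle. We fill in the cusps when treating $X_n$ as a Riemann surface.
\item $e_n:[0,1]\to X_n$ parametrises the \emph{equator} formed by the arches, with $e_n(j/n)=q_j$.
\item $\alpha_n$ is the hyperbolic area measure of $X_n$ and $\beta_n$ is the counting measure on its cusps, both scaled to have mass one.
\end{itemize}
\end{notation}

\begin{theorem}\label{thm:main}
Let $\phi_n:X_n\to\Chat$ be the conformal map sending $q_0,q_{\lfloor n/3\rfloor},q_{\lfloor 2n/3\rfloor}$ to $\infty,0,1$. Let $\mu_h$ be the area measure of the unit area $\sqrt2$-LQG sphere. Let $\eta$ be an independent space-filling $\mathrm{SLE}_8$ loop on it, parametrised by $\mu_h$, in the coordinate where $\eta(0),\eta(\frac13),\eta(\frac23)$ are $\infty,0,1$. Then for every $a>0$,
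\[
\bigl(\phi_n\circ e_n,\ (\phi_n)_*\alpha_n,\ (\phi_n)_*\beta_n\bigr)\longrightarrow(\eta,\mu_h,\mu_h)
\]
in law as $n\to\infty$, for the uniform topology on curves and the weak topology on measures.
\end{theorem}

The theorem has a consequence purely about moduli spaces. An equator of $X\in\cM_{0,n}$ is an oriented simple cycle of geodesic arcs which visits each cusp once. For odd $n$, it determines tangent horocycles, and we let $W(X,e)$ be their total length. Put
\[
\mathcal Z(X)=\sum_{\text{equators }e}e^{-aW(X,e)}.
\]

\begin{corollary}\label{cor:polyakov}
Fix $k\geqslant4$. Normalise $\mathcal Z\,\Omega^{\mathrm{WP}}$ to a probability measure on $\cM_{0,n}$ and push it forward by the forgetful map to $\cM_{0,k}$. As $n\to\infty$ through odd integers, the result converges weakly to the probability measure proportional to
\[
\Bigl\langle V_\gamma(0)V_\gamma(1)V_\gamma(\infty)\prod_{i=4}^kV_\gamma(z_i)\Bigr\rangle\prod_{i=4}^k\dd^2z_i .
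\]
Here the bracket is the correlation function of Liouville conformal field theory \cite{DKRV} at $\gamma=\sqrt2$, that is, at matter central charge $-2$.
\end{corollary}

\begin{remark}[scope]
The weight $\mathcal Z$ plays the part of the matter field. The unweighted Weil--Petersson measure, for which one expects $\gamma=\sqrt{8/3}$, is not covered here. Neither is Chekhov's action, which equals $\sum_j\log h_j$ on a necklace. See Section~\ref{sec:further}.
\end{remark}

\begin{remark}[method and sources]
We couple the two necklaces with the two Brownian excursions that encode LQG \cite{DMS,MS2}. The coupling is the dyadic one of Koml\'os--Major--Tusn\'ady \cite{KMT}, whose error at a typical time is bounded here because the steps are symmetric. It yields a map from $X_n$ to the LQG sphere with bounded Dirichlet energy. Estimating energy through $\diam^2/\mathrm{area}$ of a Lebesgue-typical cell is an idea of \cite{GMS1,GMS2}. We then show that the dilatation of any limiting map is a local function of the LQG surface, and that every such function vanishes. This step replaces the ergodic theory of \cite{GMS2}, and is akin to the homogenization of random quasiconformal maps in \cite{ARST,IM}.
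\end{remark}

\section{Background}

We collect what we need about necklaces and about LQG. The letter $C$ denotes constants depending only on $a$, and $|B|$ is the Lebesgue measure of $B$.

\subsection{Lambda length coordinates for necklaces}

Write $\lambda_{ij}$ for the lambda length between $q_i$ and $q_j$ \cite{Pen}. Tangency means that $\lambda_{j,j+1}=1$.

\begin{definition}[volume form]\label{defn:form}
Put $L_j=\log\lambda_{0j}$, so that $L_1=L_{n-1}=0$. Then $L_2,\ldots,L_{n-2}$ are global coordinates on $\cN_n$, and $\Omega_n=\dd L_2\wedge\cdots\wedge\dd L_{n-2}$.
\end{definition}

Shearing coordinates are linear in the $L_j$. So for odd $n$, the form $\Omega_n$ is a constant multiple of the form $\Omega^{\mathrm{WP}}_{\DD_n}$ of \cite{HT1}. In a decorated triangle, the horocyclic arc at a corner has length equal to the opposite lambda length divided by the two adjacent ones. Applying this to the triangles $q_0q_jq_{j+1}$ and $q_0q_iq_j$ gives
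\begin{align}
W&=\sum_{j=1}^{n-2}\bigl(2\cosh(L_{j+1}-L_j)+e^{-L_j-L_{j+1}}\bigr),\label{eq:W}\\
\lambda_{ij}&=\sum_{l=i}^{j-1}e^{L_i+L_j-L_l-L_{l+1}}\qquad(0<i<j<n).\label{eq:lambda}
\end{align}
We call the differences $L_{j+1}-L_j$ \emph{steps}.

\begin{definition}[the triangulation]
Set $L_0=L_n=-\infty$ and break ties by index. For $0<m<n$, let $i<m<j$ be the nearest indices at which $L$ is smaller than $L_m$. Let $\tau_m$ be the ideal triangle $q_iq_mq_j$, and call $m$ its \emph{middle index}.
\end{definition}

One of the $\tau_m$ is degenerate, and the other $n-2$ triangulate the polygon. Every side $q_iq_j$ of one of these triangles satisfies
\begin{equation}\label{eq:side}
L_l\geqslant\max(L_i,L_j)\qquad\text{for }i<l<j.
\end{equation}
We write $R_j$ for the coordinates of the second necklace and triangulate it in the same way. This triangulates $X_n$. By \eqref{eq:lambda}, the triangles whose vertices lie in an interval of indices inside $(0,n)$, and the way they are glued, depend only on the steps in that interval.

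\subsection{Liouville quantum gravity}\label{sec:lqg}

See \cite{GHS} for a survey. Put $\gamma=\sqrt2$ and $Q=2/\gamma+\gamma/2$. A field $h$ which looks locally like the Gaussian free field defines an area measure $\mu_h$, and a length along independent $\mathrm{SLE}_2$-type curves. Both depend locally on $h$ and are invariant under the coordinate change $h\mapsto h\circ f+Q\log|f'|$. Adding $\gamma^{-1}\log M$ to $h$ multiplies areas by $M$ and lengths by $\sqrt M$.

Let $\eta$ be a space-filling $\mathrm{SLE}_8$ from $\infty$ to $\infty$, sampled independently of $h$ and then parametrised by $\mu_h$. Its unparametrised law is invariant under Euclidean similarities. A fixed $z\in\CC$ is almost surely visited just once, at a time $t_z$. So $\partial\eta(I)$ is Lebesgue null for every interval $I$. The area parametrisation gives $\eta^{-1}(\inte\eta(I))\subset\inte I$.

\begin{notation}[boundary lengths, cells and trees]
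Let $Z=(\cL,\cR)$ record the changes in the left and right boundary lengths of the past of $\eta$. We write $Z|_I$ for its increments on $I$, and call $(\eta|_I,Z|_I)$ the \emph{cell} over $I$. The pseudo-distance
\[
d_\cL(s,t)=\cL_s+\cL_t-2\min_{[s,t]}\cL
\]
is quantum length in the tree formed by the left boundaries. We define $d_\cR$ likewise. The curve $\eta$ descends to a continuous map on each of the two trees.
\end{notation}

Let $h^0$ be the whole-plane free field with average zero on the unit circle. In the unit disk $\DD$ its covariance is $-\log|z-w|$. We use the following known facts. The unit of quantum length is chosen so that $\sigma^2$ below is the variance of the density \eqref{eq:f}.

\begin{description}
\item[Q1] (\cite{DMS}) For the \emph{$\gamma$-quantum cone}, $\cL$ and $\cR$ are independent two-sided Brownian motions of variance $\sigma^2$. Up to coordinate change, the law of $(h,\eta)$ is invariant under time shifts and under adding constants to $h$. In the circle average coordinate, $\eta(0)=0$ and $h|_\DD$ has the law of $(h^0-\gamma\log|\cdot|)|_\DD$.

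\item[Q2] (\cite{DMS,MS2}) For the \emph{unit area quantum sphere}, with $\infty$ sampled from $\mu_h$, the processes $\cL$ and $\cR$ are independent Brownian excursions on $[0,1]$ of variance $\sigma^2$. The relation $\eta(s)=\eta(t)$ is the equivalence relation generated by $d_\cL=0$ and $d_\cR=0$.

\item[Q3] (\cite{DMS,MS2}; see also \cite{GMS2}) Regard cells up to conformal maps of their interiors. For compact $I\subset(0,1)$, the law of the sphere's cell over $I$ is absolutely continuous with respect to that of the cone's.

\item[Q4] (\cite{MS1,DMS,GMS1}) For the cone and fixed $z\in\DD\setminus\{0\}$, consider $h|_{B(z,r)}$ together with the unparametrised arc of $\eta$ through $z$ in $B(z,r)$. The intersection over $r>0$ of the $\sigma$-algebras they generate is trivial. Indeed, the arc is locally determined by a second, independent free field, and free fields have trivial germs at a point.

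\item[Q5] (\cite{GHM,HS1,GMS1}) For the cone and compact $K\subset\DD\setminus\{0\}$, there is $c>0$ such that:
\begin{itemize}
\item[(a)] for all $\zeta,p>0$, with probability $1-O(\delta^p)$, each segment of $\eta$ in $\DD$ of diameter $\Delta\geqslant\delta$ contains a disk of radius $\delta^\zeta\Delta$;
\item[(b)] with probability $1-O(M^{-c})$, we have $K\subset\eta([-M,M])$, and each $\eta([t,t+1/M])$ which meets $K$ has diameter in $[M^{-1/c},M^{-c}]$.
\end{itemize}
\end{description}

Part (a) of Q5 is from \cite{GHM}. Part (b) combines it with the polynomial tail for the distance that $\eta$ travels while filling $\DD$ \cite{HS1}, and with the usual polynomial bounds for the $\mu_h$-area of disks \cite{GMS1}.

\begin{notation}[scale $n$]
Put $\cL^n_t=\sqrt n\,\cL_{t/n}$, $\cR^n_t=\sqrt n\,\cR_{t/n}$ and $\eta^n(t)=\eta(t/n)$. These belong to the field $h+\gamma^{-1}\log n$.
\end{notation}

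\section{Random necklaces and Brownian excursions}

In this section, we
\begin{itemize}
\item diagonalise the transfer operator of a random necklace (Lemma~\ref{lem:kernel});
\item couple $X_n$ with the quantum sphere (Proposition~\ref{prop:coupling}).
\end{itemize}

\subsection{The transfer operator}

Let $K_\nu$ be the modified Bessel function, and put
\begin{equation}\label{eq:f}
f(x)=\frac{e^{-2a\cosh x}}{2K_0(2a)},\qquad k(x,y)=f(y-x)\exp(-ae^{-x-y}).
\end{equation}
The probability density $f$ has Fourier transform $\hat f(s)=K_{is}(2a)/K_0(2a)$. By \eqref{eq:W}, a random necklace has density proportional to $\prod_{j=1}^{n-2}k(L_j,L_{j+1})$. Let $k_m$ be the $m$-th iterate of the kernel $k$. Macdonald's product formula says that $K_{is}(2ae^{-x})$ is an eigenfunction of $k$ with eigenvalue $\hat f(s)$. Kontorovich--Lebedev inversion \cite{Leb} therefore gives
\begin{equation}\label{eq:KL}
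k_m(x,y)=\frac2{\pi^2}\int_0^\infty s\sinh(\pi s)\,\hat f(s)^mK_{is}(2ae^{-x})K_{is}(2ae^{-y})\,\dd s.
\end{equation}
This is the counterpart for $W$ of the Mehler--Fock computation in \cite{HT1}.

\begin{lemma}\label{lem:kernel}
Put $g_v(x)=x(2\pi v^3)^{-1/2}e^{-x^2/2v}$. If $m/n\to t>0$ and $y/\sqrt n\to x>0$, then
\[
k_m(0,y)\sim\frac{2K_0(2a)}n\,g_{\sigma^2t}(x),\qquad
k_{n-2}(0,0)\sim\sqrt{\frac2\pi}\,\frac{K_0(2a)^2}{(\sigma^2n)^{3/2}}.
\]
\end{lemma}

\begin{proof}
We use $K_{is}(w)=\int_0^\infty e^{-w\cosh v}\cos(sv)\,\dd v$. It gives $|K_{is}(2a)|\leqslant Ce^{-s}$ by a contour shift, and
\[
K_{is}(2ae^{-y})=\frac{\sin(sy)}s+O(1)\qquad(y\geqslant0).
\]
Since $\sup_{s\geqslant1}|\hat f(s)|<1$, the range $s\geqslant1$ contributes an exponentially small amount to \eqref{eq:KL}. On $[0,1]$ we have $|\hat f(s)|\leqslant e^{-s^2/C}$. Substitute $s=u/\sqrt n$ and apply dominated convergence.
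\end{proof}

\subsection{The dyadic rule}

Let $S,S'$ be independent sums of $m$ independent steps of density $f$. Let $T_m$ be the increasing map which takes $N(0,m\sigma^2)$ to the law of $S$. Let $T_{m,s}$ be the increasing map which takes $N(0,2m\sigma^2)$ to the law of $S-S'$ given $S+S'=s$. We show in Appendix~\ref{app} that
\begin{equation}\label{eq:quantile}
|T_{m,s}(g)|\leqslant C|g|,\qquad
|T_{m,s}(g)-g|\leqslant\frac C{\sqrt m}\Bigl(1+\frac{|g|+|s|}{\sqrt m}\Bigr)^{11},
\end{equation}
and that $T_m$ obeys the same bounds with $s=0$.

\begin{definition}[dyadic rule]
Let $b$ be a power of two and let $B$ be a function on $[0,b]$ with $B_0=0$. We define $S_0=0,S_1,\ldots,S_b$ from the top down. First, $S_b=T_b(B_b)$. Next, suppose that $S$ has increment $s$ on a dyadic interval of length $2m$, and that the increments of $B$ on the two halves differ by $g$. Then the increments of $S$ on the two halves are to differ by $T_{m,s}(g)$.
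\end{definition}

For a Brownian motion $B$ of variance $\sigma^2$, the value $B_b$ and the numbers $g$ are independent Gaussians. So $S$ then has independent steps of density $f$.

\begin{lemma}\label{lem:dyadic}
Let $l\in[0,b]$ be an integer and let $\xi\geqslant1$. Suppose that the oscillation of $B$ on $[l-m,l+m]\cap[0,b]$ is at most $\sqrt m\,(\xi+\log m)$ for all $m\geqslant1$. Then the steps of $S$ adjacent to $l$ have size at most $C\xi$, and
\[
|S_l-B_l|\leqslant C\xi^{11},\qquad|S_b-B_b|\leqslant C(\xi+\log b)^{11}b^{-1/2}.
\]
\end{lemma}

\begin{proof}
Take nested dyadic intervals containing $l$, and let $s_m$ be the increment of $S$ on the one of length $m$. The first bound of \eqref{eq:quantile} gives
\[
|s_m|\leqslant\tfrac12|s_{2m}|+C\sqrt m\,(\xi+\log m),
\]
with the first term absent when $m=b$. Hence $|s_m|\leqslant C\sqrt m(\xi+\log m)$, and $m=1$ gives the claim about steps. By the second bound of \eqref{eq:quantile}, the error made at length $m$ is at most $C(\xi+\log m)^{11}m^{-1/2}$. Finally, $|S_l-B_l|$ is at most the sum of these errors over the powers of two $m\leqslant b$.
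\end{proof}

\subsection{The coupling}

Let $b$ be the largest power of two not exceeding $n^{3/4}$. We call the intervals $[jb,(j+1)b]$, $j\in\mathbb Z$, \emph{blocks}.

\begin{proposition}\label{prop:coupling}
There are $\delta_n\to0$ and a coupling of all the $X_n$ with one quantum sphere such that the following holds with probability tending to one. On each block in $[\delta_nn,(1-\delta_n)n]$, the steps of $L$ and $R$ are obtained from the increments of $\cL^n$ and $\cR^n$ by the dyadic rule.
\end{proposition}

\begin{proof}
By independence it is enough to treat $L$. Fix $\delta>0$ and let $[j_0,j_1]$ be the union of the blocks in $[\delta n,(1-\delta)n]$. Let $\mathsf W$ be the law of a Brownian motion $B$ on $[\delta,1-\delta]$, of variance $\sigma^2$, started from Lebesgue measure. Define $S$ on $[j_0,j_1]$ by $S_{j_0}=\sqrt nB_{j_0/n}$ and by applying the dyadic rule to $\sqrt nB_{\cdot/n}$. The law of $L|_{[j_0,j_1]}$ is then the law of $S$ under $D_n\mathsf W$, where
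\[
D_n=\frac{\sqrt n\;k_{j_0-1}(0,S_{j_0})\,k_{n-1-j_1}(S_{j_1},0)}{k_{n-2}(0,0)}
\exp\Bigl(-a\sum_{j=j_0}^{j_1-1}e^{-S_j-S_{j+1}}\Bigr).
\]
By L\'evy's modulus of continuity, Lemma~\ref{lem:dyadic} applies everywhere with $\xi=\log n$ once $n$ is large. The errors at the ends of the blocks add up to
\begin{equation}\label{eq:blocks}
O\bigl(nb^{-3/2}\log^{11}n\bigr)=o(1).
\end{equation}
So $S_j/\sqrt n-B_{j/n}\to0$ uniformly. Lemma~\ref{lem:kernel} now gives, $\mathsf W$-almost everywhere,
\[
\liminf D_n\geqslant D:=2\sqrt{2\pi}\,\sigma^3g_{\sigma^2\delta}(B_\delta)\,g_{\sigma^2\delta}(B_{1-\delta})\,\mathbf 1_{\{\min B>0\}}.
\]
The measure $D\mathsf W$ is the law of the Brownian excursion on $[\delta,1-\delta]$. As $D_n$ and $D$ both have integral one, $D_n\to D$ in $L^1$. This gives the coupling for fixed $\delta$. Now let $\delta$ tend to zero slowly.
\end{proof}

From now on we ignore those $n$ for which the coupling fails, and $[j_0,j_1]$ denotes the union of the coupled blocks. By \eqref{eq:blocks} and Lemma~\ref{lem:dyadic}, for large $n$ there is a number $c_n$ such that, for integers $l\in[j_0,j_1]$,
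\begin{equation}\label{eq:global}
|L_l-\cL^n_l-c_n|\leqslant
\begin{cases}1&\text{at the ends of blocks},\\ C\log^{11}n&\text{everywhere}.\end{cases}
\end{equation}
The same holds for $R$.

\section{Two properties of Liouville quantum gravity}

In this section, we show that
\begin{itemize}
\item the trees are regular near a Lebesgue-typical point (Proposition~\ref{prop:moments});
\item no direction at such a point is locally determined (Proposition~\ref{prop:rigid}).
\end{itemize}

\subsection{Regularity at a Lebesgue-typical point}

Lebesgue measure is singular with respect to $\mu_h$. Estimates for $Z$ at a fixed time therefore do not apply directly at the time $t_z$, and have to be transferred.

\begin{definition}[regular times]\label{defn:regular}
Let $\rho\geqslant4$ be a power of two. A time $t$ is \emph{$\rho$-regular at scale $n$} if the tree ball $A_\rho(t)=\{s:d_{\cL^n}(s,t)\leqslant\rho\}$ satisfies
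\begin{itemize}
\item[(i)] $A_\rho(t)$ can be covered by $\rho^3$ intervals of length one,
\item[(ii)] $\osc_J\cL^n\leqslant(\log\rho)^{2/3}(1+|J|)^{1/2}$ for every interval $J\subset A_\rho(t)$,
\end{itemize}
and the same holds for $\cR^n$. Let $\rho_n(t)$ be the least $\rho_0$ such that $t$ is $\rho$-regular for all $\rho\geqslant\rho_0$. Let $\kappa_n(t)$ be the supremum of $(\diam\eta^n(J))^2/|\eta^n(J)|$ over intervals $J\ni t$ of length one. Put
\[
\Lambda_n(z)=\max\{\rho_n(nt_z),\kappa_n(nt_z)\}.
\]
\end{definition}

\begin{proposition}\label{prop:moments}
On the quantum sphere, the random variables $\int_K\Lambda_n(z)^p\,\dd^2z$ are tight as $n\to\infty$, for every compact $K\subset\CC$ and every $p$.
\end{proposition}

\begin{proof}
\textsc{Step 1: reduction to the cone.}
For large $n$, every time is $\rho$-regular for all $\rho\geqslant n^{1/3}$. Indeed (i) is trivial, and (ii) follows from L\'evy's modulus of continuity. For $\rho<n^{1/3}$, the set $\eta^n(A_\rho(t))$ has spherical diameter $o(1)$. So $\Lambda_n|_K$ is eventually determined by any cell whose interior contains $K$.

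On compact subsets of that interior, a conformal map changes $\kappa_n$ and Lebesgue measure by bounded factors. Tightness survives an absolutely continuous change of law. Also, after adding a large constant to the cone's field, the cell over a fixed compact $I\subset(0,1)$ has interior in $\DD\setminus\{0\}$ with high probability. By Q1 and Q3, it therefore suffices to treat the cone, with $K\subset\DD\setminus\{0\}$.\medskip

\textsc{Step 2: fixed times.}
We claim that all $t\in[0,1]$ are $\rho$-regular, except with probability $O(\rho^{-p})$ for every $p$. This probability does not depend on $n$. By Pitman's theorem, $d_{\cL^n}(0,\pm s)$ are three-dimensional Bessel processes. So we may assume that $A_\rho(t)\subset A_{2\rho}(0)$ for all $t\in[0,1]$.

Let $s_0=0$, and let $s_{j+1}$ be the first time in $A_{2\rho}(0)$ after $s_j+\rho^2$. By transience and scaling, $s_{j+1}=\infty$ with conditional probability bounded below. So at most $\rho/2$ of the $s_j$ are finite, except with probability $O(e^{-\rho/C})$. Together with the same bound for negative times, this gives (i). The positive part of any interval in $A_{2\rho}(0)$ then lies in some $[s_j,s_j+\rho^3]$. The strong Markov property and Gaussian tails show that (ii) fails with probability $O(\rho^C\exp(-(\log\rho)^{4/3}/C))$. This proves the claim.\medskip

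\textsc{Step 3: a fixed point, at a scale polynomial in $\rho$.}
Choose $r$ so that the disks $B(z,r)$, $z\in K$, lie in one compact subset of $\DD\setminus\{0\}$, and apply Q5 to that subset. Given a field, parametrise $\eta$ by its area. Let $E_\rho(z)$ be the event that:
\begin{itemize}
\item $t_z$ is $\rho$-regular at scale one, with covering intervals in (i) that are mapped into $B(z,r)$;
\item every unit interval containing $t_z$ is mapped into $B(z,r)$, and $\kappa_1(t_z)\leqslant\rho$.
\end{itemize}
Areas and lengths are local. So $E_\rho(z)$ depends only on the unparametrised curve and on the field in $B(z,r)$.

Let $A>3/c$ and $M=\rho^A$. For the field $h+\gamma^{-1}\log M$, the event $E_\rho(z)$ fails with probability $O(\rho^{-cA})$. Indeed, Q5(b) places $t_z$ in $[-M^2,M^2]$, so regularity follows from Step~2 and a union bound. The images of the covering intervals form a connected union of at most $\rho^3$ sets. By Q5(b) they have diameter at most $M^{-c}$, and hence cannot leave $B(z,r)$. The bound on $\kappa_1$ is Q5(a) with $\delta=M^{-1/c}$ and $\zeta=c/2A$.\medskip

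\textsc{Step 4: all finer scales.}
On $B(z,r)$, the laws of $h$ and $h^0$ differ by a smooth Cameron--Martin shift. Each therefore has a square-integrable density with respect to the other. The covariance of $h^0$ in $\DD$ is translation invariant. By Cauchy--Schwarz, $E_\rho(0)$ thus fails for $h^0+\gamma^{-1}\log M$ with probability $O(\rho^{-cA/2})$.

Now let $n\geqslant M$. The average $B_s$ of $h^0$ on the circle $|w|=e^{-s}$ is a Brownian motion. It is independent of the non-radial part of $h^0$, whose law is scale invariant. Stop at the first $s$ with
\[
B_s-Qs+\gamma^{-1}\log n=\gamma^{-1}\log M,
\]
and change coordinate by $w\mapsto e^{-s}w$. This turns $h^0+\gamma^{-1}\log n$ into a field which on $\DD$ has the law of $h^0+\gamma^{-1}\log M$, and the rescaled curve is an independent copy of $\eta$. The event $E_\rho(0)$ after rescaling implies $E_\rho(0)$ before rescaling. Translate back to $z$ and use Cauchy--Schwarz again. We find that $E_\rho(z)$ fails for $h+\gamma^{-1}\log n$ with probability $O(\rho^{-cA/4})$, uniformly in $n\geqslant\rho^A$ and $z\in K$.\medskip

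\textsc{Step 5: conclusion.}
By Step~2, Q5 and union bounds, $\sup_K\Lambda_n\leqslant n^{1/A}$ with probability tending to one. On that event, $\Lambda_n(z)>\rho$ forces $E_{\rho'}(z)$ to fail for some power of two $\rho'\in[\rho,n^{1/A}]$. If $cA>4p$, the expectation of $\int_K\Lambda_n^p$ on that event is therefore bounded.
\end{proof}

\subsection{There are no local directions}

\begin{definition}[local dilatation]
A \emph{local dilatation} consists of one measurable rule for each closed dyadic interval $I\subset(0,1)$, which assigns to a cell over $I$ a function $\nu_I:\inte\eta(I)\to\overline\DD$. We require it to transform as a Beltrami coefficient: if $\eta$ is replaced by $\varphi\circ\eta$ with $\varphi$ conformal, the new value at $\varphi(z)$ is $\nu_I(z)\varphi'(z)/\overline{\varphi'(z)}$.

Let $\nu_\infty(z)$ be the limit of $\nu_I(z)$ as $I$ shrinks to $t_z$. Put $\nu_\infty(z)=0$ if there is no limit.
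\end{definition}

\begin{proposition}\label{prop:rigid}
For any local dilatation, almost surely $\nu_\infty=0$ Lebesgue-almost everywhere on the quantum sphere.
\end{proposition}

\begin{proof}
Work on the cone, with any constant added to $h$. Fix $z\in\DD\setminus\{0\}$ and a non-dyadic $v\in(0,1)$. Shift time so that $\eta$ visits $z$ at time $v$, and let $m(z,v)$ be the resulting value of $\nu_\infty(z)$. The cells involved shrink to $z$, so Q4 shows that $m(z,v)$ is almost surely constant.

A quarter turn about $z$ changes the sign of $m(z,v)$. It also preserves the law of the curve and the measure class of $h$ near $z$. Hence the constant is $0$.

Now substitute $v=t_z+u$ and use Fubini's theorem. For almost every $u$, the function $\nu_\infty$ of the shifted curve $\eta(\cdot-u)$ almost surely vanishes almost everywhere on $\DD\cap\eta([-u,1-u])$. If the added constant is large, then $\eta([-1,1])\subset\DD$ with high probability. By the two invariances in Q1, $\nu_\infty$ vanishes almost everywhere on the cone's $\eta([0,1])$. Apply Q3.
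\end{proof}

\section{A map of bounded energy}

In this section, we build a map $F_n$ from $X_n$ to the quantum sphere, and show that
\begin{itemize}
\item it is close to being a homeomorphism (Lemma~\ref{lem:homeo});
\item its energy is controlled by $\Lambda_n$ (Proposition~\ref{prop:energy}).
\end{itemize}

\subsection{The map}

\begin{lemma}\label{lem:triangle}
Let a decorated ideal triangle have lambda lengths in $[\Lambda^{-1},\Lambda]$. It has a Lipschitz map to the standard $2$-simplex, of Dirichlet energy at most $C\Lambda^4$, with two properties. The map is constant near each ideal vertex. On each side, it sends the point at signed distance $u$ from the midpoint between the horocycles to the point $\max(0,\min(1,\frac12+u))$ of the corresponding side of the simplex.
\end{lemma}

\begin{proof}
On each side, the distance from the midpoint to the incircle's point of tangency is the absolute value of the logarithm of the ratio of the other two lambda lengths. It is thus at most $2\log\Lambda$. Cut off each corner along a horocycle at depth $2\log\Lambda+1$ beyond the points of tangency, and send it to the corresponding vertex. The three cuts have length at least $1/(C\Lambda^2)$. So the map prescribed on the sides and corners is $C\Lambda^2$-Lipschitz. Extend it coordinatewise and project to the simplex. The triangle has area $\pi$, which gives the bound.
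\end{proof}

\begin{definition}
Regard $\Chat$ as the unit sphere in $\RR^3$. On each triangle of $X_n$, apply Lemma~\ref{lem:triangle}, then the affine map which sends each vertex $q_j$ to $\eta(j/n)$, and then radial projection. These maps agree along the sides, and define $F_n:X_n\to\Chat$.
\end{definition}

The projection is defined for large $n$ by part (a) of the next lemma.

\begin{lemma}\label{lem:homeo}
Almost surely there are $\varepsilon_n\to0$ such that:
\begin{itemize}
\item[(a)] The vertices of each triangle are within $\varepsilon_n\sqrt n$ of one another for $d_{\cL^n}$ or $d_{\cR^n}$, according to the polygon. A triangle of middle index $m$ is mapped by $F_n$ to within $\varepsilon_n$ of $\eta(m/n)$.
\item[(b)] Given $x,y\in X_n$ and a path from $F_n(x)$ to $F_n(y)$, there is a path from $x$ to $y$ whose image under $F_n$ stays within $\varepsilon_n$ of the given one.
\end{itemize}
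\end{lemma}

\begin{proof}
(a) Take sides $q_iq_j$ in the first polygon with $i/n\to s$ and $j/n\to t>s$. If $s>0$, then \eqref{eq:side} and \eqref{eq:global} give $\cL\geqslant\cL_s$ on $[s,t]$. If $s=0$, this inequality is trivial. In the same way $\cL\geqslant\cL_t$ on $[s,t]$. So $d_\cL(s,t)=0$ and $\eta(s)=\eta(t)$, and (a) follows by compactness.

(b) Suppose that $i/n\to s$, $j/n\to t$ and $\eta(s)=\eta(t)$. We claim that $q_i$ and $q_j$ are joined by a path whose image has diameter $o(1)$. By Q2 and symmetry we may assume that $d_\cL(s,t)=0$. If $s=t$ or $\{s,t\}=\{0,1\}$, follow the equator.

Otherwise we may take $0<s<t<1$. Follow the successive record minima of $L$, forwards from $i$ and backwards from $j$, until they meet at the minimum over $[i,j]$. Consecutive records are joined by sides. Each record $l$ has $L_l\leqslant\max(L_i,L_j)$. So any limit $v$ of $l/n$ has $d_\cL(s,v)=0$, and the claim follows.

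By compactness, for each $\varepsilon$ there is $\delta$ such that, for large $n$, cusps with $\delta$-close images are joined by a path whose image has diameter at most $\varepsilon$. The images of the cusps become dense. So we can shadow the given path by a chain of cusps and join consecutive ones.
\end{proof}

\subsection{The energy estimate}

Let $\tau$ be a triangle of the first polygon, with indices $j_0<i<m<j<j_1$. Write $d=d_{\cL^n}$. Let $\Pi(\tau)$ be the set of integers $l$ such that $[l,l+1]$ meets the subtree spanned by $i,m,j$.

\begin{lemma}\label{lem:local}
Let $l\in\Pi(\tau)$, $t\in[l,l+1]$ and $\rho=\rho_n(t)$. Then the subtree spanned by $i,m,j$ lies in $A_{C\rho}(t)$, and the lambda lengths of $\tau$ lie in $[1/(C\rho),C\rho^3]$.
\end{lemma}

\begin{proof}
For a time $s$, put $\rho_s=\max\{\rho,d(s,t)\}$. Given $r\geqslant1$, choose a power of two $\rho'$ comparable to a large multiple of $\rho_s+r$. Let $J$ be the largest interval containing $s$ within $[s-r,s+r]\cap A_{\rho'}(t)$. By (ii), all of $J$ is within distance $2\osc_J\cL^n<\rho'/2$ of $s$. So $J$ does not reach the boundary of the ball, and
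\[
\osc_{[s-r,s+r]}\cL^n\leqslant C\sqrt r\,(\log(\rho_s+r))^{2/3}.
\]
Thus Lemma~\ref{lem:dyadic} applies at each integer $s\in(j_0,j_1)$, with $\xi=C(\log\rho_s)^{2/3}$. With the first line of \eqref{eq:global}, it gives
\begin{equation}\label{eq:local}
|L_{s\pm1}-L_s|\leqslant C(\log\rho_s)^{2/3},\qquad|L_s-\cL^n_s-c_n|\leqslant C(\log\rho_s)^8.
\end{equation}

Let $D$ be the diameter of the subtree. The subtree is within $C\rho$ of $t$, and contains a time $t^*$ at which $\cL^n$ is least on $[i,j]$. We have
\[
0\leqslant L_m-L_i\leqslant L_{i+1}-L_i,\qquad0\leqslant L_m-L_j\leqslant L_{j-1}-L_j,
\]
and $L_{\lfloor t^*\rfloor}\geqslant\min(L_i,L_j)$. So \eqref{eq:local} gives
\[
D\leqslant2\max_{v\in\{i,m,j\}}(\cL^n_v-\cL^n_{t^*})\leqslant C(\log(\rho+D))^8.
\]
Hence $D\leqslant C\rho$, which is the first claim.

Now let $q_uq_v$ be a side of $\tau$ with $v>u+1$. By \eqref{eq:side}, each term of the sum \eqref{eq:lambda} for $\lambda_{uv}$ is at most one. The last term is $e^{L_u-L_{v-1}}$, and
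\[
L_{v-1}-L_u\leqslant(L_{v-1}-L_v)+(L_{u+1}-L_u)\leqslant C(\log\rho)^{2/3}.
\]
This gives the lower bound. For $u<s<v$, the term of index $s$ is at most $e^{L_u-L_s}$. Since $d(s,t^*)=\cL^n_s-\cL^n_{t^*}$, \eqref{eq:local} gives $L_s-L_u\geqslant\frac12d(s,t)-C\rho$. By (i), at most $Cr^3$ integers $s$ have $d(s,t)\leqslant r$, for any $r\geqslant\rho$. Summing gives the upper bound.
\end{proof}

\begin{proposition}\label{prop:energy}
Let $U\Subset U'\Subset\CC$ be open. Almost surely, for large $n$,
\[
\int_{F_n^{-1}(U)}|\nabla F_n|^2\leqslant C\int_{U'}\Lambda_n(z)^{19}\,\dd^2z.
\]
\end{proposition}

\begin{proof}
By symmetry we treat the first polygon. Put $H_l=\eta^n([l,l+1])$, and let $\tau$ be a triangle whose image meets $U$. By Lemma~\ref{lem:homeo}(a), its indices lie in $(j_0,j_1)$, and $H_l\subset U'$ for all $l\in\Pi(\tau)$.

These $H_l$ cover the image of the subtree, which is connected and contains the images of the three vertices. Let $\Lambda_\tau$ be the largest of the lambda lengths of $\tau$ and their reciprocals. Lemma~\ref{lem:triangle} and Cauchy--Schwarz give
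\[
\int_\tau|\nabla F_n|^2\leqslant C\Lambda_\tau^4\,\#\Pi(\tau)\sum_{l\in\Pi(\tau)}(\diam H_l)^2.
\]
Fix $l$ and any $t\in[l,l+1]$, and put $\rho=\rho_n(t)$. By Lemma~\ref{lem:local} and (i), at most $C\rho^3$ triangles have $l\in\Pi(\tau)$. Each of them has $\Lambda_\tau\leqslant C\rho^3$ and $\#\Pi(\tau)\leqslant C\rho^3$. So the total contribution of $l$ is at most $C\rho_n(t)^{18}\kappa_n(t)|H_l|$. As $t$ was arbitrary, this is at most $C\int_{H_l}\Lambda_n^{19}$. The $H_l$ overlap in null sets, so we may sum over $l$.
\end{proof}

\section{Convergence of the uniformizing maps}

Put $G_n=F_n\circ\phi_n^{-1}:\Chat\to\Chat$. It fixes $0,1,\infty$ up to $o(1)$. Dirichlet energy is conformally invariant, so $G_n$ obeys the bound of Proposition~\ref{prop:energy}. In this section, we show that
\begin{itemize}
\item the $G_n$ have subsequential limits (Lemmas~\ref{lem:tight} and~\ref{lem:limit});
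\item the dilatation of any limit vanishes (Proposition~\ref{prop:conformal}).
\end{itemize}

\subsection{Compactness}

\begin{lemma}\label{lem:tight}
The laws of the $G_n$ are tight for the uniform topology.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon$. Let $\pi_\varepsilon:\Chat\to\Chat$ be a Lipschitz map which is constant near $\infty$ and moves points by at most $\varepsilon$. By Propositions~\ref{prop:moments} and~\ref{prop:energy}, the energies of $\pi_\varepsilon\circ G_n$ are tight. Suppose that this energy is at most $E$, and that $n$ is large.

By the Courant--Lebesgue lemma, there is a small $r=r(E,\varepsilon)$ with the following property. Each point is the centre of a disk $D$, of radius in $[r,\sqrt r]$, such that $G_n(\partial D)$ lies in a disk $B$ of radius $2\varepsilon$.

By Lemma~\ref{lem:homeo}(b), all points mapped outside $2B$ lie on the same side of $\partial D$. At least two of $0,1,\infty$ are such points, and $D$ contains at most one of these three. So $G_n(D)\subset2B$. This is the required equicontinuity.
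\end{proof}

Pass to a subsequence along which $G_n$, $\eta$, $Z$, $\varepsilon_n$, the energies over a countable base of open sets (closed under finite unions), and the integrals $\int_{B(0,N)}\Lambda_n^{38}$, $N\in\mathbb N$, converge jointly in law. Call the limiting map $G$. For pathwise statements we use Skorokhod's theorem to make the convergence almost sure.

\begin{lemma}\label{lem:limit}
The map $G$ is onto, fixes $0,1,\infty$, and has connected fibres. On $G^{-1}(\CC)$ it lies in $W^{1,2}_{\mathrm{loc}}$ and is differentiable almost everywhere. Its Jacobian does not change sign, and $\nabla G=0$ almost everywhere on the set where the Jacobian vanishes.
\end{lemma}

\begin{proof}
Surjectivity follows from Lemma~\ref{lem:homeo}(a). If $G(x)=G(y)$, a Hausdorff limit of the paths given by Lemma~\ref{lem:homeo}(b) connects $x$ to $y$ within the fibre. So fibres are connected, and hence so are preimages of connected sets.

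Proposition~\ref{prop:energy}, Cauchy--Schwarz and lower semicontinuity of energy give finite random constants $C_N$ with
\begin{equation}\label{eq:ac}
\int_{G^{-1}(U)}|\nabla G|^2\leqslant C_N|U|^{1/2}\qquad\text{for open }U\subset B(0,N).
\end{equation}
As in Lemma~\ref{lem:tight}, $\diam G(D)\leqslant C\diam G(\partial D)$ for small disks $D$. Averaging over radii gives
\[
(\diam G(B(x,r)))^2\leqslant C\int_{B(x,2r)}|\nabla G|^2 .
\]
So $G$ is pointwise Lipschitz at the Lebesgue points of $|\nabla G|^2$, and Stepanov's theorem gives differentiability almost everywhere.

If the differential at $x$ is invertible, then $x$ is isolated in its fibre, and so it is the whole fibre. The Jacobian at $x$ therefore has the sign of the degree of $G$. The points with singular differential have an image of measure zero, so by \eqref{eq:ac} they carry no energy.
\end{proof}

\subsection{The dilatation is local}

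For a compact set $K$ inside an open subset $U$ of a Riemann surface, let $\capa(K,U)$ be the infimum of the energies of Lipschitz functions which equal $1$ on $K$ and have compact support in $U$.

\begin{proposition}\label{prop:conformal}
Almost surely, at almost every point where the differential of $G$ is invertible, it is conformal or anticonformal.
\end{proposition}

\begin{proof}
\textsc{Step 1: local capacities.}
Let $I\subset(0,1)$ be a closed dyadic interval. Let $A\subset A'\subset I$ be finite unions of closed rational intervals. Write $X_n(A)$ for the union of the closed triangles with middle index in $nA$, and put
\[
y_n(A,A')=\capa(X_n(A),\inte X_n(A')).
\]
We set $y_n(A,A')=\infty$ instead unless $X_n(A)\subset\inte X_n(A')$ and all vertices of $X_n(A')$ lie in blocks contained in $nI$. Let $Y_{n,I}\in[0,\infty]^{\mathbb N}$ be the list of these numbers. By \eqref{eq:lambda} and Proposition~\ref{prop:coupling}, $Y_{n,I}$ is a function of $Z|_I$.

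Pass to a further subsequence along which the $Y_{n,I}$ converge in law to limits $Y_I$, jointly with everything above. Arrange also that each pair $(Z|_I,Y_{n,I})$ converges in law under Wiener measure. Let $P_I(Z|_I,\cdot)$ be the conditional law of the second coordinate in that limit.

Let $I_1,\ldots,I_k$ have disjoint interiors. We claim that, given $(\eta,Z)$, the $Y_{I_j}$ are independent with laws $P_{I_j}(Z|_{I_j},\cdot)$. Indeed, for bounded continuous $\Phi$ and $\psi_j$ we have
\[
\EE\Bigl[\Phi(\eta,Z)\prod_j\psi_j(Y_{n,I_j})\Bigr]
=\EE_{\mathrm{Wiener}}\Bigl[\widetilde\Phi\,\prod_j\psi_j(Y_{n,I_j})\Bigr]+o(1),
\]
where $\widetilde\Phi$ is an integrable function of $Z|_{I_1},\ldots,Z|_{I_k}$ which does not depend on $n$. Approximate $\widetilde\Phi$ in $L^1$ by sums of products of bounded continuous functions of the separate $Z|_{I_j}$. The claim follows from the independence of Brownian increments.\medskip

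\textsc{Step 2: they determine the capacities of $G$.}
For $K\subset U\Subset\inte\eta(I)$, put $c(K,U)=\capa(G^{-1}K,G^{-1}U)$. Write $y(A,A')$ for the entries of $Y_I$. We claim that
\begin{equation}\label{eq:cap}
c(K,U)=\inf\{y(A,A'):\ \eta^{-1}(K)\subset\inte A,\ \eta(A')\subset U\}.
\end{equation}
For such a pair and large $n$, Lemma~\ref{lem:homeo}(a) gives $\phi_nX_n(A)\supset G^{-1}K$ and $\phi_nX_n(A')\subset G^{-1}U$. So $y(A,A')\geqslant c(K,U)$.

Conversely, continuity of capacity lets us choose $K\Subset K_1\subset U_1\Subset U$ with $c(K_1,U_1)\leqslant c(K,U)+\varepsilon$. Since $\eta^{-1}(\overline U)\subset\inte I$, there is a pair as in \eqref{eq:cap} with $\eta(A)\subset\inte K_1$ and $\inte A'\supset\eta^{-1}(\overline{U_1})$. Lemma~\ref{lem:homeo}(a) now gives $y_n(A,A')\leqslant c(K_1,U_1)$ for large $n$. This proves \eqref{eq:cap}.\medskip

\textsc{Step 3: capacities determine the dilatation.}
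For $|\nu|<1$, put $\ell_\nu(w)=w+\nu\bar w$. Say that $c$ has dilatation $\nu$ at $z$ if
\[
\lim_{r\to0}c(z+r\overline E,\,z+\theta rE)=\capa(\ell_\nu\overline E,\,\theta\ell_\nu E)
\]
for every open ellipse $E$ centred at $0$ and every $\theta>1$. By Carleman's inequality, the right side is least exactly when $\ell_\nu E$ is a disk. So there is at most one such $\nu$. Call it $\nu(z)$, and put $\nu(z)=0$ if there is none. Since $c$ is monotone in each argument, $\nu$ transforms as a Beltrami coefficient.

Suppose that $G$ has an invertible differential $T$ at $x$, and let $z=G(x)$. The fibre over $z$ is $\{x\}$. So $G^{-1}(z+rE)$ lies between the two sets $x+(1\pm o(1))rT^{-1}E$. Hence $c$ has a dilatation at $z$, and it vanishes exactly when $T$ is conformal or anticonformal.\medskip

\textsc{Step 4: the dilatation vanishes.}
By \eqref{eq:cap}, the restriction of $\nu$ to $\inte\eta(I)$ is a conformally covariant function of $(Y_I,\eta|_I)$. Average this function over $P_I(Z|_I,\cdot)$. The result is a local dilatation $\nu_I$, and by Step~1 it equals $\EE[\nu\mid\eta,Z]$ on $\inte\eta(I)$.

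Let $\psi$ be continuous with compact support in $\CC$. Split $\int\psi\nu$ over the cells of one fine dyadic generation. By Step~1 the summands are independent given $(\eta,Z)$. So
\[
\mathrm{Var}\Bigl(\int\psi\nu\Bigm|\eta,Z\Bigr)\leqslant\|\psi\|_\infty^2\sum_I|\eta(I)\cap\operatorname{supp}\psi|^2 ,
\]
and the right side tends to zero as the generation is refined. Thus $\nu=\nu_I$ almost everywhere on $\eta(I)$, for every $I$. It follows that $\nu=\nu_\infty$ almost everywhere, and $\nu_\infty=0$ by Proposition~\ref{prop:rigid}.

Finally, on the set where the differential of $G$ is invertible, the area formula shows that preimages of null sets are null. Step~3 completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:limit}, Proposition~\ref{prop:conformal} and Weyl's lemma, one of $G$ and $\overline G$ is holomorphic on the connected open set $G^{-1}(\CC)$. It has connected fibres and maps onto $\CC$, so it is a bijection. Its inverse is a univalent meromorphic function on $\CC$, and hence a M\"obius map. As $G$ fixes $0,1,\infty$, it is the identity or complex conjugation.

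By Lemma~\ref{lem:homeo}(a), $G_n\circ\phi_n\circ e_n=F_n\circ e_n$ tends uniformly to $\eta$. So along the subsequence, $\phi_n\circ e_n$ converges in law to a curve which is almost surely $\eta$ or $\bar\eta$. Exchanging the two necklaces reflects $X_n$, so the law of this limit is invariant under conjugation. The law of $\eta$ is also invariant under conjugation. Hence the two laws agree. The initial subsequence was arbitrary, so $\phi_n\circ e_n\to\eta$ in law.

Lastly, $\mu_h$ is the image of Lebesgue measure under $\eta$, and this gives the convergence of $\beta_n$. Each triangle has area $\pi$, and all but at most two of $1,\ldots,n-1$ are the middle index of exactly two triangles. Since every limit $G$ is a homeomorphism, the images of the triangles under $\phi_n$ shrink uniformly. So $\alpha_n$ has the same limit as $\beta_n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polyakov}]
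Let $n$ be odd. A point of $\cM_{0,n}$ with an equator and a starting cusp is the same thing as a pair of necklaces with a labelling of the $n$ cusps. The Weil--Petersson form has constant coefficients in the logarithms of lambda lengths \cite{Pen}. So on $\cN_n\times\cN_n$ its volume form is a constant multiple of the product of the two forms $\Omega_n$.

Unfolding the sum $\mathcal Z$ thus shows that $\mathcal Z\,\Omega^{\mathrm{WP}}$ has finite mass, and is proportional to the law of $X_n$ with uniformly random labels. By Theorem~\ref{thm:main}, the cusps labelled $1,\ldots,k$ converge in law to $k$ independent samples from $\mu_h$. The law of such samples in $\cM_{0,k}$ has the stated density. This follows from the equivalence \cite{AHS1} between the quantum sphere and the sphere of \cite{DKRV}; see \cite[Section~2]{AHS2}.
\end{proof}

\section{Further exploration}\label{sec:further}

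\subsection{Chekhov's action}
One can also weight an equator by Chekhov's expression $\prod_j(\lambda_{j,j+1}h_j)^{-1}$, with $h_j$ the full length of the horocycle at $q_j$. The steps of $L$ and $R$ are then uncorrelated but dependent, and have exponential tails. We expect the same limit, but have not proved it: Lemma~\ref{lem:local} uses the strong log-concavity of $f$.

\subsection{Other central charges and topologies}
Propositions~\ref{prop:rigid} and~\ref{prop:conformal} make little use of the value of $\gamma$. What is missing for the unweighted Weil--Petersson measure is an encoding by a walk, together with a coupling as precise as Lemma~\ref{lem:dyadic}. In another direction, sewing a crowned surface of genus $g$ to a polygon should produce Polyakov's measure on $\cM_g$ at central charge $-2$.

\appendix

\section{The quantile estimate}\label{app}

We prove \eqref{eq:quantile} for $T=T_{m,s}$. The proof for $T_m$ is the same. Let $f_m$ be the $m$-fold convolution of $f$. Given $S+S'=s$, the difference $D=S-S'$ has an even density proportional to
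\[
f_m\Bigl(\frac{s+x}2\Bigr)f_m\Bigl(\frac{s-x}2\Bigr).
\]
Since $-(\log f)''\geqslant2a$, we have $-(\log f_m)''\geqslant2a/m$ \cite{BL}. The corresponding bound for the density of $D$ is $a/m$. Caffarelli's contraction theorem \cite{Caf} then shows that $T$ is $C$-Lipschitz. As $T$ is odd, the first bound follows. In particular $D/\sqrt m$ has Gaussian tails, uniformly in $s$.

Put $u=1+(|g|+|s|)/\sqrt m$, and assume that $g\geqslant0$. If $u>m^{1/10}$, or if $m$ is bounded, then the second bound follows from $|T(g)-g|\leqslant Cu\sqrt m$. So let $u\leqslant m^{1/10}$ with $m$ large. Because $f$ is even, the saddle point expansion \cite{Dan} has no cubic term:
\[
f_m(x)=\frac1{\sqrt{2\pi m\sigma^2}}\exp\Bigl(-\frac{x^2}{2m\sigma^2}+O\Bigl(\frac1m+\frac{x^4}{m^3}\Bigr)\Bigr),\qquad|x|\leqslant m^{2/3}.
\]
The range $|D|>m^{2/3}$ has probability $O(e^{-m^{1/3}/C})$. This is negligible beside a Gaussian tail at $Cu\sqrt m$. So if $N$ has law $N(0,2m\sigma^2)$, then
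\[
\mathbb P(D>x)=\mathbb P(N>x)\bigl(1+O(u^4/m)\bigr)\qquad\text{for }0\leqslant x\leqslant Cg.
\]
Take $x=T(g)$, for which the left side equals $\mathbb P(N>g)$. On $[0,\infty)$, the derivative of $-\log\mathbb P(N>x)$ is at least $1/(C\sqrt m)$. Hence $|T(g)-g|\leqslant Cu^4/\sqrt m$, as required.\qed

\end{document}
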